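# Free vibrations of the cubic string exist for every period

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $T>0$ and either sign, the equation $u_{tt}-u_{xx}\pm u^3=0$ with Dirichlet conditions has a continuous, nonstationary, $T$-periodic weak solution. No arithmetic condition on $T$ is needed.

## 1. Introduction

Consider
$$u_{tt}-u_{xx}\pm u^3=0,\qquad u(t,0)=u(t,\pi)=0,\qquad u(t+T,x)=u(t,x).\tag{1}$$
The known existence results depend on the arithmetic of $T/\pi$.

* For rational $T/\pi$, existence is due to Rabinowitz [R]; see also [BCN] and the survey [B]. The global results for variable coefficients, from Barbu–Pavel [BP] to Wei–Ji [WJ], also assume rationality. So do the recent constructions for (1) in [F, FM2].
* Bambusi–Paleari [BaP] and Berti–Bolle [BB1] treated a null set of strongly nonresonant irrational frequencies.
* Gentile–Mastropietro–Procesi [GMP] and Berti–Bolle [BB2] obtained Cantor sets of positive measure.

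By scaling, the last results give almost every $T$. However, all these sets of periods together are meagre. To my knowledge no Liouville value of $T/\pi$ was covered.

**Theorem.** *For every $T>0$ and either sign there is a continuous $u\not\equiv0$ on $\mathbb R^2$ that is odd in $t$ and in $x$, is $2\pi$-periodic in $x$, and solves (1) in the sense of distributions.*

Being odd in $t$, the solution is not stationary. The functions $nu(nt,nx)$ form an unbounded sequence of $T$-periodic solutions. The substitution $y=u/\sqrt c$ gives every period for $cy_{tt}-(cy_x)_x\pm c^2y^3=0$ when $(\sqrt c)''=0$, which is the borderline class of coefficients in [BP, WJ]. I do not claim that $u$ has finite energy or that $T$ is its minimal period.

**Method.** We treat $\lambda=3\langle u^2\rangle$ as a free parameter, where $\langle\cdot\rangle$ denotes the mean. Travelling waves on different rational lines of the frequency lattice then nearly decouple. We restore the constraint on $\lambda$ by adding such waves, possibly infinitely many, at nearly resonant frequencies.

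Several ingredients are borrowed: symmetric subspaces [C, WJ], duality [BCN], travelling waves [LS, BaP], and reduction to singular sites [CW]. Section 5 is in the spirit of convex integration. Resonant side branches were observed numerically in [FM1].

## 2. Preliminaries

### 2.1 Normalization and the four cases

Exchanging $t$ and $x$ and dilating reduces the theorem to the sign $+$.

A *mode* is a vector $\xi=(l,k)$ with both entries odd. Our unknowns are series $\sum\hat u(\xi)e^{i(lt+kx)}$ over modes, with $\hat u(-\xi)=\hat u(\xi)$. The coefficients are real, except when we apply Cauchy estimates. Call $u$ *symmetric* if it equals its *mirror image* $-u(t,-x)$. With $\omega=2\pi/T$, it suffices to find a continuous symmetric $u\ne0$ with
$$qu=u^3,\qquad q(\xi)=\xi^+\xi^-,\qquad \xi^\pm=\omega l\pm k,\tag{2}$$
where $q$ acts as a Fourier multiplier. Note that
$$|\xi^+\eta^--\xi^-\eta^+|=2\omega|\det(\xi,\eta)|.\tag{3}$$

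The substitution $k_0u(l_0t,k_0x)$ shows that the theorem is invariant under multiplying $\omega$ by a positive rational. So assume that $\omega>1$ is as close to $1$ as we wish. In the rational case take $\omega=1+1/(2n)$. Then $q\neq0$ on modes, and in the rational case $|q|\to\infty$.

Let $\varepsilon_0$ be a small absolute constant, fixed in Sections 4 and 5. A *line* is a set $\mathbb Zv$ with $v$ a primitive mode. It is *small* if $0<q(v)<\varepsilon_0$. The first case is:

**(F)** Only finitely many lines have $0<q(v)\le\varepsilon_0/4$.

If (F) fails, $\omega$ is irrational. Normalize $v^+>0$ and list the small lines as $v_j$, $j\in\mathbb Z$, by increasing $v^+/v^-$, so that $v_{1-j}$ is the mirror of $v_j$. Put $\mu_j=q(v_j)$ and $N_j=v_j^+$. For $i<j$, (3) gives $v_j^+v_i^-\ge2$. Hence
$$\frac{N_j}{N_i}\ge\frac1{\mu_i},\qquad \frac{v_i^-}{v_j^-}\ge\frac1{\mu_j},\qquad D_{ij}=D_{ji}:=\Big(\frac{v_j^+v_i^-}{v_j^-v_i^+}\Big)^{1/2}\ge(\mu_i\mu_j)^{-1/2}.\tag{4}$$
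We have $D_{ik}\le D_{ij}D_{jk}$, with equality when $j$ lies between $i$ and $k$. Also, for $\eta\in\mathbb Z^2$,
$$\sum_{j:\ \eta\notin\mathbb Zv_j}|\det(\eta,v_j)|^{-1/2}\le C.\tag{5}$$
Indeed, for all but one $j$, the integer $|\det(\eta,v_j)|$ is comparable to $\max(|\eta^+|v_j^-,|\eta^-|v_j^+)$, and (4) applies.

The second case is:

**(S)** $\inf\mu_j=0$, and for some $R$ and all small $t$, at most $R$ indices $j\ge1$ have $\mu_j\in[t^2,t]$.

Suppose neither case holds. Call $b\ge1$ *$n$-good* if $\mu_p\le\mu_b^{1/2}$ for at least $n$ indices $1\le p<b$ and for infinitely many $p>b$. Let $\Sigma$ be the set of positive limits of sequences $q(m_nv_{b_n})$, with $m_n$ odd and $b_n$ $n$-good.

If $\inf\mu_j=0$, there are intervals $[t^2,t]$ with $t\to0$ containing more and more of the $\mu_j$. Taking late indices from them gives $n$-good $b_n$ with $\mu_{b_n}\to0$, so $\Sigma=(0,\infty)$.

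If $\inf\mu_j>0$, pass to subsequences along which $\mu_{b_n}$ converges. This shows that $\Sigma\cap(0,\varepsilon_0)$ consists of all limits in $(0,\varepsilon_0)$ of $q$ along distinct modes. This set is relatively closed and meets $(0,\varepsilon_0/4]$.

So for some $\varepsilon\le\varepsilon_0/2$ one of the following holds:

**(G)** $\inf\mu_j>0$, and $\varepsilon\in\Sigma$ is the left endpoint of a gap of $\Sigma$.

**(D)** $[\varepsilon,1.1\varepsilon]\subset\Sigma$.

### 2.2 Decoupling of lines

Outside case (F), rescale $u$ by $\sqrt\varepsilon$. In case (S), $\varepsilon$ is chosen in Section 6. Put $Q=q/\varepsilon$, $\hbar_j=Q(v_j)^{1/2}$ and $\mathcal N(u)=u^3-3\langle u^2\rangle u$. It suffices to solve
$$\mathcal F(u,\lambda):=(Q-\lambda)u-\mathcal N(u)=0,\qquad \sigma:=\lambda-3\langle u^2\rangle=0\tag{6}$$
with $\lambda>0$ and $u$ symmetric. Such a solution is automatically nonzero.

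Let $\Lambda=(1+|Q|)^{1/2}$. Define spaces $X$ and $Y$ by
$$\|u\|=\|u\|_X=\sum\Lambda|\hat u|,\qquad \|u\|_Y=\sum\Lambda^{-1}|\hat u|.$$
Elements of $X$ are continuous. We write $\|\cdot\|_p$ for $L^p$ norms. A *weight* is an even submultiplicative function $\varpi\ge1$ on $\mathbb Z^2$. Inserting it in these sums defines $X_\varpi$ and $Y_\varpi$.

**Lemma 1.** *For a line $\mathbb Zv$, the function*
$$|\xi|_v=\frac{2\omega}{|q(v)|}\operatorname{dist}\Big(\frac{\xi^+v^-}{2\omega},\mathbb Z\Big)$$
*is even and subadditive on $\mathbb Z^2$. It satisfies $|mv|_v=|m|$ when $|mq(v)|\le1$, and*
$$|\xi|_v\le\min_\pm\Big|\frac{\xi^\pm}{v^\pm}\Big|,\qquad |q(\xi)|\ge|\xi|_v\,|\det(\xi,v)|.\tag{7}$$

*Proof.* By (3), $\xi^+v^-$ may be replaced by $\xi^-v^+$ in the definition. This gives the first inequality. The product of these two numbers is $q(\xi)q(v)$, and one of them has modulus at least $\omega|\det(\xi,v)|$. This gives the second. The rest is immediate. ∎

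We write $|\xi|_j$ for $|\xi|_{v_j}$. Let $\mathcal N_0(u)$ be the sum, over all lines, of $\mathcal N$ applied to the part of $u$ on that line.

**Lemma 2.** *As trilinear maps $X_\varpi^3\to Y_\varpi$, $\mathcal N$ has norm at most $C$ and $\mathcal N-\mathcal N_0$ has norm at most $C\sqrt\varepsilon$.*

*Proof.* The coefficient of three input modes in $\mathcal N$ is $1$ minus the number of opposite pairs among them.

Suppose four modes with $|q|\le1/4$ sum to zero. Let $\mathbb Zv$ contain one of them, and let $mv$ be the sum of those on this line. Then $|mq(v)|\le1$, so Lemma 1 gives $|m|=|mv|_v\le3/4$. Thus $m=0$. The four modes are therefore collinear, or they form two opposite pairs on different lines. In the latter case the coefficient is zero.

So every term of $\mathcal N-\mathcal N_0$ has an input or output with $|q|>1/4$, and there $\Lambda\ge(4\varepsilon)^{-1/2}$. ∎

### 2.3 Travelling waves

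**Lemma 3.** *There are $\bar\lambda>1$ and an analytic function $M$ on $[1,\bar\lambda]$ with*
$$M(1)=0,\qquad M'(1)=\tfrac23,\qquad M'>\tfrac13,\qquad 3M(\bar\lambda)=\bar\lambda,$$
*such that the following holds. Let $\xi=nv$ be a mode with $n>0$ and $\nu=Q(\xi)>0$, and let $1<\lambda/\nu\le\bar\lambda$. Then $\mathcal F(h,\lambda)=0$ has a solution supported on odd multiples of $\xi$, with*
$$\langle h^2\rangle=M_\nu(\lambda):=\nu M(\lambda/\nu).$$
*The profile $h/\sqrt\nu$ is analytic in $\alpha=(\lambda/\nu-1)^{1/2}$, with leading term $\frac2{\sqrt3}\alpha\cos(\xi\cdot(t,x))$. On the line $\mathbb Zv$, the operator $D\mathcal F(h):X\to Y$ is invertible. For $\nu\asymp1$ its inverse has norm at most $C(n/\alpha)^{C_1}$, with $C_1\geq 1$ absolute.*

*Proof.* For $0<p\le1/2$, let $\mathsf K,\mathsf E$ be the complete elliptic integrals with parameter $p$. Put $\Omega=2\mathsf K/\pi$ and $\gamma=\mathsf E/\mathsf K-1+p$. The function $H(s)=\sqrt{2p}\,\Omega\operatorname{cn}(\Omega s\mid p)$ satisfies
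$$-H''=AH+H^3,\qquad A=\Omega^2(1-2p),\qquad \langle H^2\rangle=2\Omega^2\gamma.$$
The standard derivative formulas give
$$\gamma'=\frac12-\frac{\gamma^2}{2p(1-p)},\qquad \frac{\Omega'}\Omega=\frac{\gamma}{2p(1-p)}.$$
Hence $\gamma\le p/2$, $\gamma'\ge3/8$ and $A'<0$. Moreover
$$\lambda/\nu:=A+3\langle H^2\rangle=\Omega^2(1-2p+6\gamma)$$
has positive derivative. Take $h=\sqrt\nu H(\xi\cdot(t,x))$, and let $\bar\lambda$ correspond to $p=1/2$. This gives everything except the invertibility.

The operator $L=-\partial_s^2-A-3H^2$ satisfies $L\partial_pH=A'H$. It annihilates the odd function $H'$ and the even function
$$Z=H+sH'-(2A/A')\partial_pH.$$
Here $Z(0)\ge H(0)$ and $|Z'(\pi n)|=\pi n|H''(0)|$. Variation of constants on $[0,\pi n]$ with Neumann conditions therefore inverts $L$ on even $2\pi n$-periodic functions, with an $L^2$ bound polynomial in $n/\alpha$.

Now $\nu^{-1}D\mathcal F(h)=L+6\langle H\,\cdot\rangle H$, and
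$$1+6\langle HL^{-1}H\rangle=(\lambda/\nu)'/A'$$
is bounded away from zero. So the same bound holds for $D\mathcal F(h)$. Expanding its inverse twice around $(1+Q)^{-1}$ and using Cauchy–Schwarz gives the bound from $Y$ to $X$. ∎

For fixed $n$ and $\alpha$, a longer expansion has an arbitrarily smoothing remainder. So the inverse is also bounded from $Y_\varpi$ to $X_\varpi$, uniformly over weights with $\varpi(mv)\le(1+|m|)^4$.

## 3. Case (F)

Split a dyadic shell $|\xi|\asymp N$ according to which of $|\xi^\pm|$ is larger. In the first half, the modes with $|q|\le M$ lie in a box $|\xi^+|\le CN$, $|\xi^-|\le CM/N$, of area $O(M)$. By Pick's theorem, its lattice points are either collinear or at most $CM$ in number. The boxes are nested, and the second half is similar. So after removing two lines from each shell, at most $CM$ modes have $|q|\le M$, for every $M>0$. Thus
$$\sum_{\text{remaining modes of the shell}}\big(|q|^{-4/3}+|q|^{-2}\big)\le C.\tag{8}$$

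By (F) and (8), for $N_0$ large the multiplier $q^{-1}\mathbf 1_{\{q>0,\ |\xi|>N_0\}}$ has $\ell^2$ norm at most $C(\varepsilon_0)$ on every shell. Hausdorff–Young bounds each dyadic piece from $L^{4/3}$ to $L^4$. The Littlewood–Paley inequalities then bound the whole multiplier by a constant $C_*=C_*(\varepsilon_0)$.

Consequently
$$S=\sup\Big\{\sum|\hat f|^2/q:\ f\text{ symmetric},\ \|f\|_{4/3}=1\Big\}<\infty.$$
Testing with $\sin t\sin x$ gives $S\ge c/(\omega^2-1)$, so we may assume $S>6C_*$.

Take a maximizing sequence $f+g_n$ with $g_n\rightharpoonup0$ and $\|g_n\|_{4/3}^2\to\gamma$. In $L^{4/3}$ we have [BCL]
$$\tfrac12(\|a+b\|^2+\|a-b\|^2)\ge\|a\|^2+\tfrac13\|b\|^2.$$
Taking $a=f+g_n/2$ and $b=g_n/2$ gives $\|f\|_{4/3}^2+\gamma/6\le1$. Split the positive part of the quadratic form and apply Fatou's lemma to the negative part. This gives $S\le S\|f\|_{4/3}^2+C_*\gamma$.

Hence $\gamma=0$ and $f$ is a maximizer. Varying by trigonometric polynomials shows that $u=S^{-1/2}f^{1/3}$ solves (2), with $\|u\|_4^2=1/S$.

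It remains to prove continuity. Let $u_h$ be the translate of $u$ by $h$. Put $\delta=u_h-u$ and $W=u_h^2+u_hu+u^2\ge\delta^2/4$. Then $q\delta=W\delta$ and $\|W\|_2\le3/S$. By Fejér summation,
$$\langle W\delta^2\rangle=\sum q|\hat\delta|^2\le C|h|^2+C_*\|W\delta\|_{4/3}^2\le C|h|^2+\tfrac12\langle W\delta^2\rangle.$$
Therefore $\|\delta\|_4\le C|h|^{1/2}$ and $\|u_h^3-u^3\|_{4/3}\le C|h|$.

Consider the Littlewood–Paley piece of $u$ at frequency $N$. Off the two removed lines, its coefficients have $\ell^1$ norm $O(N^{-1})$, by (8) and Hausdorff–Young. On each removed line it is a trigonometric polynomial in one variable, of degree $O(N)$ and $L^4$ norm $O(N^{-1/2})$. By Bernstein's inequality it is uniformly $O(N^{-1/4})$. Summing over dyadic $N$ shows that $u$ is continuous. ∎

## 4. A local reduction, and case (G)

Let $\mathcal C_j$ be the set of modes on line $j$ with $|Q-1|\le1/2$. It has at most $\mu_j^{-1/2}$ elements. Let $P_j$ be the corresponding projection, $P=\sum P_j$, and $y_j=P_jy$.

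Define *band* $\beta$ by $N_\beta\le|\xi^+|<N_{\beta+1}$. It contains $\mathcal C_\beta$. Write $u_\beta$ for the part of $u$ in band $\beta$, and $\|u\|_{\rm loc}=\sup_\beta\|u_\beta\|$. By (3),
$$\eta\in\mathbb Z^2,\quad 0<|\eta^+|<N_p\quad\Longrightarrow\quad|\eta^-|\ge1/N_p.\tag{9}$$

Split $\mathcal N$ into *blocks* by fixing the bands of its three inputs and its output. Suppose each of the four bands is either $\le i$ or $\ge i'$, where $i<i'$, and that both kinds occur. Choose signs so that the four modes sum to zero, and let $\eta$ be the sum of the low ones. If $\eta=0$, the coefficient vanishes. Otherwise (9) gives $|\eta^-|\ge1/N_{i+2}$, so some high mode has $|q|\ge N_{i'}/(3N_{i+2})$. The norm of the block from $X^3$ to $Y$ is therefore at most
$$C(\varepsilon N_{i+2}/N_{i'})^{1/2}.\tag{10}$$
By (4), (10) and Lemma 2, a block whose bands have diameter $d$ has norm at most $C16^{-d}$. For $\mathcal N-\mathcal N_0$ the bound is $C\sqrt\varepsilon\,16^{-d}$. The constants do not depend on $\varepsilon_0\le16^{-6}$.

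**Lemma 4.** *There is an absolute $r_0>0$ with the following property. Let $y\in PX$, $\|y\|_{\rm loc}\le r_0$ and $|\lambda-1|\le1/4$. Then there is a unique $U=U(y,\lambda)$ with*
$$PU=y,\qquad (1-P)\mathcal F(U,\lambda)=0,\qquad \|U\|_{\rm loc}\le2r_0.$$
*It is holomorphic, and $\|U\|_{\rm loc}\le2\|y\|_{\rm loc}$. The same holds with any weight inserted in the norms.*

*Put $G_j=P_j\mathcal N(U)$, $E_j(y)=G_j(y)-G_j(y_j)$ and $\partial_i=\partial/\partial y_i$. Then*
$$\|\partial_iU_j\|+\|\partial_iG_j\|\le C2^{-|i-j|},\qquad \|\partial_iE_j\|\le C\sqrt\varepsilon\,\|y\|_{\rm loc}^2\,2^{-|i-j|}.\tag{11}$$

*Proof.* By the block bounds, the map $u\mapsto y+(Q-\lambda)^{-1}(1-P)\mathcal N(u)$ is a contraction. Its derivative also contracts the norms $\sup_\beta2^{|\beta-i|}\|u_\beta\|$. With $\mathcal N_0$ in place of $\mathcal N$, the fixed point is $\sum_jU(y_j)$. Subtracting the two fixed point equations, and then their derivatives, gives the last estimate. ∎

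In particular $\|U\|\le C\|y\|$. The first equation in (6) becomes
$$\Phi(y,\lambda):=(Q-\lambda)y-G(y,\lambda)=0.$$
For real data $D_yG$ is symmetric, because $D_y\Phi$ is a Schur complement of $D\mathcal F$.

Suppose $y,y'$ are bounded in $X$ and the distance between their sets of indices tends to infinity. Every band is far from one of the two sets, so (11) gives
$$\|U(y+y')-U(y)-U(y')\|\to0,\quad\text{and likewise for }G.\tag{12}$$

**Proof of the theorem in case (G).** For a large integer $B$, the function $\sigma_0(\lambda)=\lambda-6BM(\lambda)$ has a zero $\lambda_*=1+a^2$, with $a^2\sim1/(4B)$ and $\sigma_0'(\lambda_*)<0$. By (G), only finitely many modes have $|Q-\lambda_*|<a^2/2$. Call their lines exceptional. Let $\mathcal D$ be the span of the modes with $Q=\lambda_*$.

Choose $B$ modes with $Q\to1$, on lines whose indices and mutual distances tend to infinity. Let $y^0(\lambda)$ be $P$ applied to the sum of their waves and the mirror images. In this proof $o(1)$ refers to this limit, with $B$ fixed.

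We claim that the compression of $D_y\Phi(y^0,\lambda_*)$ to $\mathcal D^\perp$ has a uniformly bounded inverse. First omit $E$, so that the operator is block diagonal.

* On a wave line, the entry of the fundamental mode is $2a^2+O(a^4)+o(1)$. The other diagonal entries are bounded away from zero independently of $B$, because $\inf\mu_j>0$. The off-diagonal entries are $O(a^2)$.
* On every other line the operator is $Q-\lambda_*$.

Off the exceptional lines, the inverse thus has norm at most $Ca^{-2}$, with $C$ absolute. By (11), $\|DE\|\le C\sqrt\varepsilon a^2$, which is absorbed if $\varepsilon_0$ is small. The rows of $DE$ on the exceptional lines are $o(1)$, by (11) and Cauchy's estimate. This proves the claim.

The implicit function theorem now solves the equations on $\mathcal D^\perp$, for $(x,\lambda)$ in a fixed neighbourhood of $(0,\lambda_*)$ in $\mathcal D\times\mathbb R$. By (12), the solution is $y^0(\lambda)+\tilde y(x,\lambda)+o(1)$, where $\tilde y=x+O(|x|^3)$ is the solution without waves.

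Restrict to symmetric $x$, with one cosine amplitude $x_j$ for each mirror pair of lines. By the proof of Lemma 2, the remaining equations and $\sigma$ converge uniformly to
$$\big(\lambda_*-\lambda+\tfrac34x_j^2\big)x_j+O(|x|^5),\qquad \sigma_0(\lambda)-3|x|^2+O(|x|^4).$$
Where the last expression vanishes, $\lambda_*-\lambda=c|x|^2+O(|x|^4)$ with $c>0$. There the vector of first expressions has positive inner product with $x$, for small $x\ne0$. So $(0,\lambda_*)$ is an isolated zero of Brouwer degree $\pm1$. A zero therefore persists before the limit, and it solves (6). ∎

## 5. Case (D)

Fix $s=1000C_1$. Then take $\varepsilon_0$ small, and then $a_*>0$ small.

A *configuration* on a compact interval $I\subset[1,1.1]$ consists of a finite set $\mathcal B$ of indices, a mode $\xi_b$ on each line $b\in\mathcal B$, and numbers $0<a_b\le a_*$. We require that these data be mirror invariant and that:

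* $a_b^2\le\lambda-Q(\xi_b)\le10a_b^2$ on $I$;
* between $b$ and any other element of $\mathcal B$ there are at least $s^2\log(1/a_b)$ indices $p$ with $\mu_p\le\mu_b^{1/2}$. Call such indices *$b$-separators*.

Let $h_b(\lambda)$ be the wave of $\xi_b$, with mirror waves chosen as mirror images. Define
$$r_j=\max_{b\in\mathcal B}(a_b\mu_b/D_{bj})^s\quad(j\notin\mathcal B),\qquad r_b=(a_b\mu_b)^{s/21}\quad(b\in\mathcal B).$$

**Proposition 5.** *For $\lambda\in I$ there is a symmetric $y(\lambda)=\sum_bPh_b(\lambda)+z(\lambda)$ with $\|z_j\|\le r_j$. There are closed sets $Z_j$, $j\notin\mathcal B$, of measure at most $r_j^{1/2}$, such that $\Phi(y(\lambda),\lambda)=0$ outside $Z=\bigcup Z_j$. The function $u(\lambda)=U(y(\lambda),\lambda)$ is Lipschitz in $X$, with constant $C\sum_ba_b^{-1}$.*

*Proof.* Put $g_j=G_j|_{y_j=0}$ for $j\notin\mathcal B$, and $g_b=E_b$ for $b\in\mathcal B$. Fix $C_0\geq 4$ with $\|Ph_b\|\le C_0a_b/2$. Steps 1 and 2 show that
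$$\|g_j\|\le r_j^{20}\quad\text{for all }j\tag{13}$$
on the complex polydisc given by $\|y_i\|\le2r_i$ for $i\notin\mathcal B$, $\|y_b\|\le C_0a_b$, and $|\lambda-1|\le1/4$.

*Step 1: $j\notin\mathcal B$.* Use the weight $\varpi(\xi)=r_j^{-40\hbar_j|\xi|_j}$. On $\mathcal C_i$ with $i\ne j$, (7) gives $\hbar_j|\xi|_j\le2/D_{ij}$. We also have
$$r_j\ge r_iD_{ij}^{-s}\ \ (i\notin\mathcal B),\qquad r_j\ge(a_b/D_{bj}^3)^s\ \ (b\in\mathcal B).$$
Since $D_{ij}\ge1/\varepsilon_0$, it follows that $\varpi\le2r_i^{-1/2}$ on $\mathcal C_i$ and $\varpi\le2a_b^{-1/2}$ on $\mathcal C_b$. So Lemma 4 applies to $y-y_j$ with this weight. On $\mathcal C_j$ we have $\varpi\ge r_j^{-28}$, and (13) follows.

*Step 2: $j=b\in\mathcal B$.* Let $n=\lceil8s\log(1/a_b)\rceil$ and $\theta=\mu_b^{n/2}\le(a_b\mu_b)^{4s}$. On each side of $b$, erase the coordinates of $y$ up to the $7n$-th $b$-separator. If a side contains no element of $\mathcal B$, erase all of it. The erased coordinates have $r_i\le(a_b\mu_b)^s$, so $G_b$ changes by $O((a_b\mu_b)^s)$. What remains has the form $y^-+y_b+y^+$.

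Suppose data are supported on indices strictly between $i$ and $i'$. The weights $1+|\xi^+|/N_{i'}$ and $1+N_i|\xi^-|$, together with (9), give
$$\|U_\beta\|+\|G_\beta\|\le C\min(N_{i'}/N_\beta,\ N_{\beta+1}/N_i).$$
Each of the two bounds uses only the corresponding one-sided support condition. Hence, up to $O(\theta)$ in $\|\cdot\|_{\rm loc}$, the functions $U(y^-)$, $U(y_b)$, $U(y^+)$ occupy sets of bands separated by at least $4n$ $b$-separators.

By (10), a block with inputs from two of these sets has norm at most $C\min(\theta^{1/2},16^{-d})\le C\theta^{1/4}4^{-d}$. So the sum of the three functions solves the contraction equation of Lemma 4 up to $O(\theta^{1/4})$. Therefore $G_b(y^-+y_b+y^+)=G_b(y_b)+O(\theta^{1/4})$, which proves (13).

*Step 3: Lipschitz bounds.* Substitute $y=\sum Ph_b(\lambda)+z$, and give $z$ the norm $\sup_i\|z_i\|/r_i$. Note that $\|\partial_\lambda h_b\|\le C/a_b$.

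Put $L_b=20\log_2(1/a_b)$. If $|j-b|\le2L_b$, then $r_j\le a_b$. A given $j$ satisfies $|j-b|\le L_b$ for at most one $b$. By (11), (13) and Cauchy's estimate,
$$\|\partial_bg_j\|\le C\min(r_j^{20}/a_b,\ 2^{-|b-j|}).$$
Thus $\|\partial_bg_j\|/a_b$ is at most $Cr_j^{18}$ if $|j-b|\le L_b$, and at most $Cr_j^{10}2^{-|b-j|/4}$ otherwise. Hence $g_j$ is $Cr_j^{10}$-Lipschitz in $(z,\lambda)$.

For $j\notin\mathcal B$ write $G_j=g_j+H_jy_j$, where the symmetric matrix $H_j$ is the average of $\partial_jG_j$ over the segment from $0$ to $y_j$. We have $\|\partial_bH_j\|\le C2^{-|b-j|}$.

If $|b-j|\le L_b$, erase the coordinates with $|i-b|>2L_b$. This changes $\partial_bH_j$ by $O(a_b^{20})$ and leaves $\|y\|_{\rm loc}\le Ca_b$. Since $\partial_bG_j=\partial_bE_j$, (11) and Cauchy's estimate give
$$\|\partial_bH_j\|\le C\sqrt\varepsilon\,a_b+Ca_b^{20}.$$
Summing over $b$, we find that $H_j$ is $C(\sqrt\varepsilon+a_*)$-Lipschitz in $(z,\lambda)$.

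*Step 4: a regularized equation.* Put $\phi_j(x)=x/\max(x^2,r_j^2)$. Let $\mathcal L_b$ be the derivative of $y_b\mapsto\Phi_b(y_b,\lambda)$ at $Ph_b$. By Lemma 3,
$$\|\mathcal L_b^{-1}\|=\|P_bD\mathcal F(h_b)^{-1}P_b\|\le r_b^{-1/10}.$$
Also $a_b^{-1}\le r_b^{-1/10}$. On real $z$ consider the map
$$z_j\mapsto\phi_j(Q-\lambda-H_j)g_j\quad(j\notin\mathcal B),\qquad z_b\mapsto z_b-\mathcal L_b^{-1}\Phi_b(y,\lambda).$$

The function $\phi_j$ is $r_j^{-2}$-Lipschitz on symmetric matrices in the Hilbert–Schmidt norm, and the dimension is at most $r_j^{-1/s}$. Moreover $\Phi_b=\mathcal L_bz_b+O(\|z_b\|^2)-g_b$. So the $j$th component of the map, and its Lipschitz constant in $(z,\lambda)$, are $O(r_j^{3/2})$. There is therefore a unique fixed point $z(\lambda)$ in the unit ball. It is $1$-Lipschitz, and it is symmetric by uniqueness.

Along it, every eigenvalue of $Q-\lambda-H_j$ decreases at rate at least $1/2$. Let $Z_j$ be the set of $\lambda$ for which some eigenvalue lies in $[-r_j,r_j]$. Then $|Z_j|\le4r_j^{1-1/s}\le r_j^{1/2}$. Outside $Z$ the regularization is inactive, so $\Phi=0$. The Lipschitz bound on $u$ follows from (11). ∎

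**Adding a pair of waves.** Start from a configuration whose positive indices are $1$-good. The empty configuration, with $u=0$ and $Z=\emptyset$, is allowed. Let $I'\subset I$, $\nu\in[1,1.1]$ and $a\le a_*$ satisfy $2a^2\le\lambda-\nu\le9a^2$ on $I'$.

By (D), there are modes with $Q\to\nu$ on $n$-good lines $b\to\infty$. Adding one of them and its mirror, with $a_b=a$, gives a configuration on $I'$ for large $n$. We claim that for large $n$,
$$|Z^{\rm new}|\le|Z\cap I'|+a^{20},\qquad |\sigma^{\rm new}-\sigma+6M_\nu|\le Ca^{20}(1+\|u\|_2).\tag{14}$$

The new pair contributes $O(a^{21})$ to $\sum r_j$ and to $\sum_{j\notin\mathcal B}r_j^{1/2}$. This proves (14) if the old configuration is empty.

Otherwise, each fixed $r_j$ is eventually unchanged. By (11), every coordinatewise limit of the new fixed points is a fixed point of the old map. By uniqueness, each fixed $z_j$ and $H_j$ converges to its old value, uniformly in $\lambda$. Apply the reverse Fatou lemma to a large finite union of the closed sets $Z_j^{\rm new}$, and bound the remaining ones by $r_j^{1/2}$. This gives the first inequality. The second follows from (12) and dominated convergence.

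**Proof of the theorem in case (D).** Let $\delta$ be small and $\Delta_n=2^{-n}\delta^3$. We construct configurations on nested intervals $I_n$ of length $\Delta_n^2$ such that
$$|\sigma_n-\Delta_n|\le\frac{\Delta_n}{10}\ \text{ on }I_n,\qquad |Z^{(n)}|\le\big(\tfrac12-\Delta_n\big)|I_n|,\qquad \sum_ba_b^{-1}\le C\Delta_n^{-1/2}.$$
The last bound makes the oscillation of $\sigma_n$ on $I_n$ of size $O(\Delta_n^{3/2})$. So it suffices to control $\sigma_n$ at the midpoint $\lambda_c$.

Centre $I_0$ at $\lambda_c=1.05$. Choose $\nu\in[\lambda_c-8\delta,\lambda_c-3\delta]$ and an integer $B\asymp1/\delta$ with $6BM_\nu(\lambda_c)=\lambda_c-\Delta_0$. Add $B$ pairs successively, each with $a=\sqrt\delta$. The errors in (14) total $O(\delta^9)$, so stage $0$ holds.

Given stage $n$, let $I_{n+1}$ be a quarter of $I_n$ containing the least measure of $Z^{(n)}$. At its midpoint, choose $\nu$ with
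$$6M_\nu(\lambda_c)=\sigma_n(\lambda_c)-\Delta_{n+1}\in[0.4\Delta_n,\,0.6\Delta_n].$$
Add one pair with $a^2=\Delta_n/30$. Then (14) gives stage $n+1$.

Now pick $\lambda_n\in I_n\setminus Z^{(n)}$. The corresponding $y^n$ solve $\Phi=0$, and $\sigma_n(\lambda_n)\to0$. Their coordinates are dominated by $C\sum_ba_b2^{-|b-j|}$, where $b$ runs over all waves ever added. This is summable in $j$, because $\sum a_b<\infty$. So a subsequence converges in $X$, and its limit gives a solution of (6). ∎

## 6. Case (S)

Here the resonant lines may be too sparse for the preceding argument. Instead we put a small wave on every one of them.

### 6.1 The base solution

Arrange the sufficiently small $\mu_j$, $j\ge1$, in decreasing order $\mu^{(i)}$. Then $\mu^{(i+R)}\le(\mu^{(i)})^2$. So there is a sequence $i_n\to\infty$ with
$$\mu^{(i_n-1)}/\mu^{(i_n)}\to\infty,\qquad \mu^{(i_n+i)}/\mu^{(i_n)}\to c_i\quad(0\le i\le R).$$
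Here $c_0=1$ and $c_R=0$. The lines with $c_i>0$, and their mirrors, are the *base lines*. All later lines in this arrangement, and their mirrors, are the *long lines*.

Fix a large odd $m_0$. For $\lambda\in[m_0^2,\bar\lambda m_0^2]$ and each $i\ge1$ with $c_i>0$, let $m_i$ be the odd integer with $1\le\sqrt{\lambda/c_i}-m_i<3$. Consider
$$\lambda-6\sum_{c_i>0}M_{m_i^2c_i}(\lambda).$$
The terms with $i\ge1$ are $O(m_0)$, so this function is positive at the left endpoint and negative at the right endpoint. It is right-continuous and all its jumps are upward. Hence it has an interior zero $\lambda_*$. Freeze the $m_i$ at $\lambda_*$, and put $\varepsilon=\lambda_*\mu^{(i_n)}$.

From now on, $o(\cdot)$ refers to $n\to\infty$, uniformly over all long lines and all stages below. Constants may depend on $R$, $c_i$ and $m_i$.

Relabel the long lines as $j=\pm1,\pm2,\dots$, with $-j$ the mirror of $j$ and $\hbar_1\ge\hbar_2\ge\cdots$. Then
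$$\hbar_1=o(1),\qquad \hbar_{j+R}\le\hbar_j^2\quad(j\geq 1).\tag{15}$$
Every line that is neither base nor long has $Q(v)<0$ or $Q(v)>2$. In this section $P=\sum P_j$ runs over long lines only.

Let $u_0(\lambda)$ be the symmetric sum of the base waves. It solves $\mathcal F=0$ with $\mathcal N_0$ in place of $\mathcal N$. By Lemmas 2 and 3, the implicit function theorem gives $U(y,\lambda)$ near $u_0$ with
$$PU=y,\qquad (1-P)\mathcal F(U,\lambda)=0,$$
for $\|y\|$ and $|\lambda-1|$ below a fixed constant. The same holds in $X_\varpi$ if $\varpi(mv)\le(1+|m|)^4$ on the base lines. Define $G$ and $\Phi$ as before.

At $y=0$, $\sigma$ converges in $C^1$ to a function $\sigma_0$ with $\sigma_0(1)=0$ and $\sigma_0'(1)<-1$. So it has a zero $\lambda^0=1+o(1)$.

Let $\mathcal R$ be the inverse of $(1-P)D\mathcal F(U)(1-P)$. The matrix $\Lambda\mathcal R\Lambda$ is symmetric and bounded on $\ell^1$. Hence it is bounded on $\ell^2$.

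For a long line $j$, put $u'=U(y-y_j,\lambda)$ and $d_{ij}=|\det(v_i,v_j)|$. Define $t_j^{-1}=2\varepsilon\sup_{i\ne j}\hbar_i/d_{ij}$, where $i$ runs over base and long lines. By (7), $|mv_i|_j\le|m|\varepsilon\hbar_i^2/d_{ij}$. So the weight $(1+t_j|\xi|_j)^4$ is allowed for $u'$, and
$$\sum_\eta(1+t_j|\eta|_j)^4\,|\widehat{u'^{\,p}}(\eta)|\le C\qquad(p=1,2,3).\tag{16}$$
Put $\tau_j=t_j^{-4}$. By (5), $\sum\tau_j^{1/2}=o(1)$.

With $s=v_j\cdot(t,x)$, define the potential
$$V_j(y,\lambda)(s)=3\sum_{0<|m|\le10/\hbar_j}\widehat{u'^{\,2}}(mv_j)e^{ims}.$$
It is even and $\pi$-periodic, and $\sum m^4|\hat V_j(m)|\le C\tau_j$.

### 6.2 One long line

Fix $j$ and drop it from the notation, so that here $P$ means $P_j$. Freeze one such potential $V$. Choose $e=1+o(1)$ such that
$$\phi(s)=\hbar^{-1}\int_0^s\sqrt{e+V}$$
has $\phi(\pi)/\pi$ odd. The possible values of $e$ are spaced by $(4+o(1))\hbar$.

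Let $\chi=\chi(Q)$ be a smooth cutoff, equal to $1$ for $|Q-1|\le1/8$ and to $0$ for $|Q-1|\ge1/4$. On functions with spectrum in $\mathcal C_j$, define
$$\mathcal T=P(Q-e-V),\qquad \|g\|_*=\|\chi g\|_2+\sqrt\hbar\|g\|_2,\qquad \|f\|_{(j)}=\|f\|_2+\hbar^{-1}\|\mathcal Tf\|_*,$$
$$\Psi(f,\lambda)=\mathcal Tf-(\lambda-e)f-P\mathcal N(f).$$
Let $\psi=\chi[(e+V)^{-1/4}\cos\phi]$ be the truncated WKB eigenfunction.

**Lemma 6.** *(i) We have*
$$\|f\|_\infty+\hbar^{-1/2}\|(1-\chi)f\|_2\le C\|f\|_{(j)},\qquad \sqrt\hbar\,\|f\|\le C(\sqrt\hbar+\tau)^{1/2}\|f\|_{(j)}.$$

*(ii) Fix $\Gamma$. Let $\hbar\le\lambda-e\le\Gamma\hbar$ and $a(\lambda)^2=\frac43(\lambda-e)$. In the norm $\|\cdot\|_*$, $\Psi(a\psi,\lambda)$ is $o(\hbar^{3/2})$ and its total $\lambda$-derivative is $o(\hbar^{1/2})$. The operator $\mathcal L=D_f\Psi(a\psi,\lambda)$ satisfies*
$$\|f\|_{(j)}\le C_\Gamma\hbar^{-1}\|\mathcal Lf\|_*.$$

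*Proof.* The symbol of $\chi$ is $C\hbar$-Lipschitz in $m$, so $[\chi,V]=o(\hbar)$ on $L^2$. On the support of $1-\chi$ we have $|Q-e|\ge1/10$. Therefore
$$\|(1-\chi)f\|_2\le C\|\mathcal Tf\|_2+C\hbar\|f\|_2\le C\sqrt\hbar\|f\|_{(j)}.$$
Since $|\mathcal C_j|\le C/\hbar$, this also bounds $\|(1-\chi)f\|_\infty$.

For $F=\chi f$ we have $(Q-e-V)F=\chi\mathcal Tf+o(\hbar)\|f\|_2$. Put $Z=e^{-i\phi}(F-iF'/\phi')$. Then $F=\operatorname{Re}(Ze^{i\phi})$, $Z(-s)=\overline{Z(s)}$, and
$$Z'=ie^{-i\phi}\Big(\frac{(Q-e-V)F}{\hbar^2\phi'}+\frac{F'\phi''}{\phi'^2}\Big).\tag{17}$$
So $\|Z\|_{H^1}\le C\|f\|_{(j)}$, which bounds $\|F\|_\infty$.

With $\gamma=\sqrt\hbar+\tau$ we have $\|(Q-e)f\|_2\le C\gamma\|f\|_{(j)}$ and $\sum_{\mathcal C_j}(\gamma^2+(Q-e)^2)^{-1}\le C/(\gamma\hbar)$. Cauchy–Schwarz completes (i).

For (ii), note that $\hbar\phi'\to1$ uniformly. So, up to $o(1)$ in $L^2$, both $\chi$ and $P$ preserve $Ze^{\pm i\phi}$ and annihilate $Ze^{\pm3i\phi}$, whenever $Z$ is bounded in $H^1$. Thus $\psi=\cos\phi+o(1)$ in $L^2$. Direct differentiation and the commutator bound give $\|\mathcal T\psi\|_2=o(\hbar)$, so $\psi$ is bounded by (i). It follows that $P\mathcal N(\psi)=-\frac34\psi+o(1)$. The first two claims now follow from
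$$\Psi(a\psi,\lambda)=a\mathcal T\psi-a^3\big(\tfrac34\psi+P\mathcal N(\psi)\big).$$

Suppose the last claim fails. Then along some sequence $\|f\|_{(j)}=1$ and $\|\mathcal Lf\|_*=o(\hbar)$. Pass to a subsequence with $a^2/\hbar\to\alpha>0$ and with $Z$ converging uniformly and weakly in $H^1$. Denote the limit again by $Z$. In $L^2$,
$$\tfrac34f+D\mathcal N(\psi)f=\tfrac34\operatorname{Re}\big[(2\operatorname{Re}Z-4\langle\operatorname{Re}Z\rangle)e^{i\phi}+Ze^{3i\phi}\big]+o(1).$$
Taking weak limits in (17) gives
$$Z'=\tfrac{3i\alpha}4\big(\operatorname{Re}Z-2\langle\operatorname{Re}Z\rangle\big).$$
So $\operatorname{Re}Z$ is constant, and taking means shows that it is zero. Then $\operatorname{Im}Z$ is constant and odd, so $Z=0$. Thus $\|f\|_2\to0$, and the equation gives $\|\mathcal Tf\|_*=o(\hbar)$. This contradicts $\|f\|_{(j)}=1$. ∎

### 6.3 Coupling between long lines

Suppose finitely many long lines have been *activated*, meaning that each has a frozen potential $V_j^0$ and a value $e_j$. Call $y$ *admissible* if it is supported on these lines and $\|y_j\|_{(j)}\le2\sqrt{\Gamma\hbar_j}$. The admissible set is convex. By Lemma 6,
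$$\|y_j\|\le C(\sqrt{\hbar_j}+\tau_j)^{1/2},\qquad\text{so}\quad\|y\|=o(1).\tag{18}$$
Measure a variation $(f,\dot\lambda)$ of $(y,\lambda)$ by
$$\Delta=|\dot\lambda|+[f],\qquad [f]=\max_i\sqrt{\hbar_i}\,\|f_i\|_{(i)},$$
and write $d$ for the derivative in this direction.

**Lemma 7.** *Put $\mathcal E_j=G_j-P_j(V_jy_j+\mathcal N(y_j))$. For admissible $y$ and $\lambda=1+o(1)$,*
$$\|\mathcal E_j\|_*=o(\hbar_j^{3/2}),\qquad \|d\mathcal E_j\|_*=o(\sqrt{\hbar_j})\Delta,\qquad \|dV_j\|_2=o(1)\Delta,$$
$$d\sigma=\sigma_0'(1)\dot\lambda-3\sum_jd\|y_j\|_2^2+o(1)\Delta.$$

*Proof.* Write $u=U(y,\lambda)=y+w=u'+y_j+r$, $\hbar=\hbar_j$ and $\mathcal W=D\mathcal N(u)$. Put
$$\kappa_j=\sqrt{\hbar_j}+\tau_j+\sqrt\varepsilon\sum_{\eta\notin\mathbb Zv_j}\frac{|\widehat{u'}(\eta)|+|\widehat{u'^{\,2}}(\eta)|}{|\det(\eta,v_j)|^{1/2}}.$$
Replacing $u'$ by $u$ changes $\kappa_j$ by $O(\|y_j\|)$. So (5) and (18) give $\sum\kappa_j=o(1)$.

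*Step 1: two product estimates.* Let $g$ have frequencies $mv_j$ with $0<|m|\le10/\hbar$. Let $f_i$ have spectrum in $\mathcal C_i$, with $i\ne j$. Then
$$\|\Lambda^{-1}(u'g)\|_2\le C\kappa_j\|g\|_2,\qquad |\langle u'f_ig\rangle|\le C(\varepsilon\hbar_i/d_{ij})^{1/2}\|f_i\|_2\|g\|_2.\tag{19}$$

For the first estimate, the frequencies $\eta$ of $u'$ with $|\eta|_j\ge1/2$ contribute $O(\tau_j)$, by (16). For the others, $|\eta+mv_j|_j\ge1/2$. If $\eta\notin\mathbb Zv_j$, then (7) gives $|Q(\eta+mv_j)|\ge|\det(\eta,v_j)|/(2\varepsilon)$. If $\eta=m'v_j$, then $|m'|>1/\mu_j$, and so $Q(\eta+mv_j)\ge\hbar^{-2}$.

For the second estimate, (7) applied to $v_i$ gives $|Q|\ge d_{ij}/(2\varepsilon\hbar_i)$ on the spectrum of $f_ig$. Moreover $\|f_ig\|_2=\|f_i\|_2\|g\|_2$ and $\|\Lambda u'\|_2\le C$.

*Step 2: the component $w$.* Let $f$ have spectrum in $\mathcal C_j$, and let $f^e$ be its part with $|Q-1|>1/4$. Put $|f|_\circ=\|f\|_2+\hbar^{-1/2}\|f^e\|_2$. Then $|f|_\circ\le C\|f\|_{(j)}$, and $\|\cdot\|_*$ is at most a constant times the dual norm of $|\cdot|_\circ$.

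Since $P_ju'=P_jr=0$,
$$\mathcal Wf=3(u'^2-\langle u'^2\rangle)f+6u'(y_jf-\langle y_jf\rangle)+D\mathcal N(y_j)f+\mathrm{Rem}.\tag{20}$$
Every term of $\mathrm{Rem}$ contains $r$, and $\|\mathrm{Rem}\|_2\le C\|r\|_2\|f\|_\infty$. We claim that
$$\|\Lambda^{-1}(1-P)\mathcal Wf\|_2\le C\kappa_j\sqrt\hbar\,|f|_\circ+C\|r\|_2\|f\|_\infty.\tag{21}$$

The second and third terms of (20) are covered by (19) and $\|y_j\|_\infty\le C\sqrt\hbar$. For the first term, call $\eta$ *fast* if $|\eta|_j\ge1/(100\hbar)$. The fast frequencies of $u'^2$ contribute $O(\hbar^4)$, by (16). A frequency $\eta\neq0$ that is not fast is of one of three types.

* If $\eta\notin\mathbb Zv_j$, then $|Q|\ge|\det(\eta,v_j)|/(2\varepsilon\hbar)$ on $\eta+\mathcal C_j$.
* If $\eta=m'v_j$ with $|m'|>1/\mu_j$, then $Q\ge\hbar^{-2}$ on $\eta+\mathcal C_j$.
* If $\eta=m'v_j$ with $|m'|<1/(100\hbar)$, then only $f^e$ can be shifted out of $\mathcal C_j$. These frequencies contribute $O(\tau_j)\|f^e\|_2$.

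This proves (21).

Next, $dw=\mathcal R(1-P)(\sum_i\mathcal Wf_i+\dot\lambda u)$. Increase the $j$th coordinate linearly from $0$ to $y_j$. Then (21) and Gronwall's inequality give $\|r\|_2\le C\kappa_j\hbar$. Since $\|f\|_\infty\le C\hbar^{-1/2}\|f\|_2$, the last term of (21) is absorbed by the first. Consequently
$$\|\Lambda(dw-\dot\lambda\,\partial_\lambda w)\|_2=o(1)\Delta,\qquad \|\Lambda\,dw\|_2\le C\Delta.\tag{22}$$

This gives the formula for $d\sigma$, because $\langle u^2\rangle=\|y\|_2^2+\|w\|_2^2$ and $\|y\|=o(1)$. Applying (22) at $y-y_j$, together with (19) and (5), gives the bound on $dV_j$, since $\langle g\,dV_j\rangle=6\langle u'g\,du'\rangle$.

*Step 3: the resonant components.* For $g$ with spectrum in $\mathcal C_j$,
$$\langle g\,dG_j\rangle=\sum_i\langle g\,\mathcal Wf_i\rangle+\langle dw\,\mathcal Wg\rangle.$$
The last term is $o(\sqrt\hbar)|g|_\circ\Delta$, by (21) and (22).

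For $i=j$, use (20). Its first and third terms give exactly $V_jf_j+D\mathcal N(y_j)f_j$. A sum of three elements of $\mathcal C_j$ is fast, so the second term contributes $O(\hbar^4)\|f_j\|_2\|g\|_2$. The remainder contributes $O(\kappa_j\hbar)\|f_j\|_\infty\|g\|_2$.

For $i\ne j$, the form is symmetric, so we may suppose $\hbar_j\le\hbar_i$. Apply (20) to $g$ and pair with $f_i$. The spectrum of $gf_i$ is fast, which handles the first term. The second is bounded by (19). The third is orthogonal to $f_i$. The remainder contributes at most $C\|r\|_2\|f_ig\|_2$. Hence
$$|\langle g\,\mathcal Wf_i\rangle|\le C\Big[(\varepsilon/d_{ij})^{1/2}+\kappa_j(\hbar_j/\hbar_i)^{1/2}\Big]\sqrt{\hbar_i\hbar_j}\,\|f_i\|_2\|g\|_2.$$
By (5) and (15), the symmetric matrix defined by the bracket has row sums $o(1)$. Together with the bound on $dV_j$, this proves the bound on $d\mathcal E_j$.

Finally, at $y_j=0$ we have $\mathcal E_j=P_j(u'^3)=O(\hbar^4)$. Integrating in $y_j$ gives the bound on $\mathcal E_j$. ∎

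### 6.4 Activating all long lines

For $J\ge1$ put $\ell_J=\sum_{i\ge J}1000^{\,i-J+1}\hbar_i$. By (15) there is $\Gamma=\Gamma(R)$ with
$$1000\hbar_J\le\ell_J\le\Gamma\hbar_J/2,\qquad \ell_{J+1}\le\ell_J/1000.$$
Fix a small $\delta>0$, and then take $n$ large. The constants below do not depend on $\delta$. We work with symmetric $y$, so line $j$ determines line $-j$.

We construct $(y^J,\lambda^J)$, supported on $|j|\le J$, such that $\Phi_j=0$ for $|j|\le J$ and $\sigma=0$. Start from $(0,\lambda^0)$.

Given stage $J-1$, activate the lines $\pm J$. Take $V_J^0=V_J(y^{J-1},\lambda^{J-1})$, and choose $e_J$ with
$$\ell_J\le\lambda^{J-1}-e_J\le1.01\ell_J.$$
Write $y_j=a_j(\lambda)\psi_j+z_j$ for $1\le j\le J$. Let $z^{J-1}$ be the previous value of $z$, extended by zero. Define
$$I_J=\{|\lambda-\lambda^{J-1}|\le0.9\ell_J\},$$
$$\mathcal U_J=\{z:\ \|z_j\|_{(j)}\le\delta\sqrt{\hbar_j}\ \text{for all }j,\quad [z-z^{J-1}]\le\ell_J\}.$$
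We maintain the inductive conditions $z^J\in\mathcal U_J$ and $|\lambda^J-\lambda^{J-1}|\le0.85\ell_J$. They make the intervals $I_J$ nested, so Lemma 6 applies to every active line.

Every point of $\mathcal U_J\times I_J$ is admissible and lies within $\Delta$-distance $C\ell_j$ of $(y^{j-1},\lambda^{j-1})$, for each $j\le J$. Lemma 7 therefore gives $\|V_j-V_j^0\|_2=o(\hbar_j)$. Since
$$\Phi_j-\Psi_j=-P_j\big((V_j-V_j^0)y_j\big)-\mathcal E_j,$$
we obtain
$$\|\Phi_j-\Psi_j\|_*=o(\hbar_j^{3/2}),\qquad \|d(\Phi_j-\Psi_j)\|_*=o(\sqrt{\hbar_j})\Delta.\tag{23}$$
These bounds also hold while $y_{\pm J}$ is being increased from zero.

For $\lambda\in I_J$, consider the map $z\mapsto(z_j-\mathcal L_j^{-1}\Phi_j)_j$. By Lemma 6 and (23):

* its $j$th component has norm at most $(C\delta^2+o(1))\sqrt{\hbar_j}$;
* its Lipschitz constant for $[\cdot]$ is at most $C\delta$;
* at fixed $z$, we have $\|\partial_\lambda\Phi_j\|_*\le C\delta\sqrt{\hbar_j}$.

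The map moves $z^{J-1}$ by at most $C\delta\ell_J$ in $[\cdot]$. For the component $J$ this follows from the first item. For $j<J$, $\Phi_j$ vanished at stage $J-1$, and we have only moved $\lambda$ by at most $\ell_J$ and switched on $y_{\pm J}$. So it follows from the third item and (23).

Thus the map is a contraction of $\mathcal U_J$. Its fixed point satisfies
$$[z(\lambda)-z^{J-1}]\le C\delta\ell_J,\qquad [z'(\lambda)]\le C\delta.$$
Along it, $\frac d{d\lambda}\|y_j\|_2^2=\frac23+O(\delta)$ on each of the $2J$ active lines. For small $\delta$, the last formula of Lemma 7 gives
$$\frac{d\sigma}{d\lambda}\le-1-3.99J\ \text{ on }I_J,\qquad |\sigma(\lambda^{J-1})|\le(4.04+0.01J)\ell_J.$$
Since $(4.04+0.01J)/(1+3.99J)<0.85$, the function $\sigma$ has a zero $\lambda^J$ within $0.85\ell_J$ of $\lambda^{J-1}$. This completes the induction.

The bounds (18) are summable and independent of $J$. So a subsequence of $(y^J,\lambda^J)$ converges in $X\times\mathbb R$. Its limit satisfies $\Phi_j=0$ for all $j$ and $\sigma=0$, and hence gives a solution of (6).

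This settles case (S) and completes the proof of the theorem. ∎
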